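\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{bombieri}{Bombieri's estimate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title{Exponential sums over parabolas, circles and squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the frequencies of a trigonometric polynomial on $\T^2$ lie on the
parabola $\{(n,n^2)\}$ or on a circle centered at the origin, then its
weak $L_6$ norm is at most an absolute constant times its $L_2$ norm.
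This proves Bourgain's conjecture that the parabola is a $\Lambda(p)$
set for all $p<6$, gives the exact order $(\log N)^{1/6}$ of the
periodic Strichartz constant, and extends the Cooke-Zygmund bound for
toral eigenfunctions from $p=4$ to all $p<6$. The proof is a stopping
time argument along powers of one prime. Averaging over many primes
instead, we show that the $\Lambda(4)$ constant of the first $N$ values
of any nonlinear integer polynomial is $O(\sqrt{\log N})$. In particular,
Rudin's conjecture on the squares holds up to a logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}

A classical inequality of Cooke \cite{Co} and Zygmund \cite{Z} says that
a trigonometric polynomial $f$ on $\T^2$ whose frequencies lie on a
circle centered at the origin satisfies $\|f\|_4\le C\|f\|_2$, whatever
the radius. The same holds for the parabola, and for the same reason: a
nonzero vector is a difference of two points of the curve in at most two
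ways. Our main result raises the exponent from $4$ to $6$.

One cannot simply replace $4$ by $6$. Bourgain \cite{B3} observed that
\begin{equation}\label{example}
 \|f\|_6^6\ge c\log N
 \quad\text{for}\quad
 f(x,y)=N^{-1/2}\sum_{n=1}^N e(nx+n^2y),
\end{equation}
where $e(t)=e^{2\pi it}$. It turns out that such a logarithm can only come
from adding up many dyadic levels of $|f|$. No choice of coefficients
makes a single level contribute more than a constant.

\begin{theorem}\label{main}
Let $\Gamma\subset\Z^2$ be the parabola $\{(n,n^2):n\in\Z\}$, or the set
of lattice points on a circle centered at the origin. Then every
trigonometric polynomial $f$ with frequencies in $\Gamma$ satisfies
\begin{equation}\label{weak}
 \mu\{|f|>\lambda\}\le C\lambda^{-6}\|f\|_2^6
 \qquad\text{for all }\lambda>0.
\end{equation}
\end{theorem}
\noindent (Throughout, $\T=\R/\Z$, $\mu$ is the Haar probability measure,
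and $C,c,C_0$ are positive absolute constants.)

\head{Convex geometry: prescribed coordinate sections.}
A set of characters is a {\em $\Lambda(p)$ set}, $p>2$, if
$\|f\|_p\le K\|f\|_2$ on its span for some $K$; the least such $K$ is its
$\Lambda(p)$ constant. Geometrically, the set selects a nearly Euclidean
coordinate section of the unit ball of $L_p$. In \cite{V}, which was the
starting point of this work, the search for such sets serves as the model
problem on coordinate sections of convex bodies.

Bourgain \cite{B1} and Talagrand \cite{T} find large $\Lambda(p)$ sets by
random selection, and the combinatorial method of \cite{V} also chooses
its own coordinates. These methods do not apply when the coordinates are
prescribed. Two classical test cases of that situation are the parabola
and the squares. Theorem \ref{main} settles the first.

\begin{corollary}\label{lambda p}
Let $f$ be as in Theorem \ref{main}.

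(i) For $2\le p<6$ we have $\|f\|_p\le C(6-p)^{-1/6}\|f\|_2$.

(ii) If $f$ has at most $N$ nonzero coefficients, $N\ge2$, then
$$
 \|f\|_6\le C(\log N)^{1/6}\|f\|_2 .
$$
\end{corollary}

For the parabola, $f$ is a periodic solution of the free Schr\"odinger
equation, and these are Strichartz estimates. Boundedness for $p<6$ was
conjectured by Bourgain \cite{B3}, who proved the $L_6$ estimate for
$|n|\le N$ with the factor $\exp(C\log N/\log\log N)$. Decoupling
\cite{BD} gives the factor $N^\varepsilon$. Guth, Maldague and Wang
\cite{GMW} obtained $(\log N)^C$, and Guo, Li and Yung \cite{GLY} lowered
this to $(\log N)^{2+\varepsilon}$. By \eqref{example}, part (ii) is
optimal. So is the growth in (i) as $p\to6$: apply H\"older's inequality
to \eqref{example} with $\log N$ of order $1/(6-p)$. For the Schr\"odinger
equation in two space dimensions, the sharp logarithm at the critical
exponent was found by Herr and Kwak \cite{HK} by a different method.

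For circles, $f$ is an eigenfunction of the Laplacian on $\T^2$, and (i)
is a bound independent of the eigenvalue. Such a bound is conjectured for
all $p<\infty$; we know of no earlier one for any $p>4$.

Part (ii) shows that in any $N$ points of $\Gamma$ the equation
$\xi_1+\xi_2+\xi_3=\xi_4+\xi_5+\xi_6$ has at most $CN^3\log N$ solutions.
For circles, Bombieri and Bourgain \cite{BB} had the bound $CN^{7/2}$. A
recent preprint of Cushman, Demeter and Wu \cite{CDW}, which we quote
from memory, gives $C_\varepsilon N^{3+\varepsilon}$ on every strictly
convex curve.

\head{Number theory: the squares.}
Rudin \cite{Ru} asked whether the squares form a $\Lambda(p)$ set for all
$p<4$, and the affirmative answer is known as Rudin's conjecture. The
$\Lambda(4)$ constant of the first $N$ squares is at least
$c(\log N)^{1/4}$. Bourgain conjectured that it is at most a power of
$\log N$, see \cite{B2}, \cite{Ch}, \cite{CG}. The classical upper bound,
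which comes from the divisor function, is $\exp(C\log N/\log\log N)$.
We prove Bourgain's conjecture, for the squares and for all other
nonlinear polynomial sequences.

\begin{theorem}\label{polynomials}
Let $q$ be a polynomial with integer coefficients of degree at least $2$.
Then for all $N\ge2$ and all complex $a_n$,
$$
 \Big\|\sum_{n=1}^N a_n e(q(n)x)\Big\|_4
 \le C(q)\sqrt{\log N}\,\Big(\sum_{n=1}^N|a_n|^2\Big)^{1/2}.
$$
\end{theorem}

By interpolation, the $\Lambda(p)$ constant of the first $N$ squares is at
most $C(\log N)^{1-2/p}$ for $2<p\le4$. By the Cauchy-Schwarz inequality,
every set $A$ of squares in $[1,N]$ has $\#(A+A)\ge c(\#A)^2/\log^2N$.

\head{The method.}
Both proofs average over finite subgroups of the torus. For Theorem
\ref{main} we cut the curve into about $\lambda^2$ blocks of equal
$\ell_2$ mass and form their square function. It is close to its mean
outside a set of measure $O(\lambda^{-2})$. A stopping time divides the
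exceptional set into cosets of finite subgroups, and on each coset a
fourth moment identity gains another factor $\lambda^{-4}$.

Separating a square function into its mean and an oscillating part is the
idea of the high-low method of \cite{GMW}, and its non-archimedean form is
due to \cite{GLY}. Cutting by mass rather than by length is familiar from
\cite{CK}, and the passage from bilinear to linear estimates follows the
pattern of \cite{BG}. The new point is that a single square function,
adapted to the coefficients, controls all scales at once. Theorem
\ref{polynomials} combines the principle of Gallagher's larger sieve
\cite{Ga} with the use of complete exponential sums as in Heath-Brown's
square sieve \cite{HB}.

\head{Remarks. 1.}
We do not prove Rudin's conjecture itself, which allows no dependence on
$N$. The exact power of the logarithm for the squares at $p=4$ is left
between $1/4$ and $1/2$.

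{\bf 2.} Fourth moments on the squares are also the subject of the very
recent preprint \cite{X}. We have not been able to compare its statements
with ours, and it may overlap with the case $q(n)=n^2$ of Theorem
\ref{polynomials}.

\section{Curved sets in $\Z^2$}\label{s:curved}

The parabola and the circles have a common feature: their curvature is a
unit in the $3$-adic sense. Theorem \ref{main} depends on nothing else.

For a rational number $r$, let $v(r)$ be the exponent of $3$ in $r$, with
$v(0)=\infty$. We write $r\equiv r' \pmod{3^j}$ if $v(r-r')\ge j$. For
$X\subset\Z$ and $\phi:X\to\Z$, consider the divided differences
$$
 \phi[n,m]=\frac{\phi(n)-\phi(m)}{n-m},\qquad
 \phi[n,m,l]=\frac{\phi[n,m]-\phi[m,l]}{n-l}.
$$
They are defined for distinct arguments and are symmetric in them.

\begin{definition}
The function $\phi$ is {\em curved} if $v(\phi[n,m])\ge0$ for all distinct
$n,m\in X$, and there is $u\in\{-1,1\}$ such that
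$\phi[n,m,l]\equiv u \pmod 3$ for all distinct $n,m,l\in X$.
\end{definition}

The following is the general form of our main result. It is proved in
Section \ref{s:weak}.

\begin{theorem}\label{curved}
Let $X\subset\Z$ be finite and let $\phi:X\to\Z$ be curved. Then
\eqref{weak} holds for every polynomial
$f(x,y)=\sum_{n\in X}a_ne(nx+\phi(n)y)$.
\end{theorem}

Curvature will enter through the next lemma. Put $\gamma(n)=(n,\phi(n))$.

\begin{lemma}\label{slopes}
Let $\phi$ be curved.

(i) For any $n\ne m$ and $n'\ne m'$ in $X$, there are rational numbers
$u_1\equiv u_2\equiv u\pmod3$ such that
\begin{equation}\label{slope identity}
 \phi[n,m]-\phi[n',m']=(n-n')u_1+(m-m')u_2 .
\end{equation}

(ii) The vectors $\gamma(n)-\gamma(m)$, $n\ne m$, are nonzero and
distinct.
\end{lemma}

\begin{proof}
(i) If $n\ne m'$, pass from $\phi[n,m]$ to $\phi[n',m']$ through
$\phi[n,m']$. Each of the two steps either changes nothing, or contributes
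the change of the argument times a second divided difference. If
$n'\ne m$, pass through $\phi[n',m]$ instead. If $n=m'$ and $n'=m$, take
$u_1=u_2=u$.

(ii) If $\gamma(n)-\gamma(m)=\gamma(n')-\gamma(m')$, then $n-n'=m-m'$ and
the left side of \eqref{slope identity} vanishes. Since
$u_1+u_2\equiv2u\not\equiv0\pmod3$, we get $n=n'$ and $m=m'$.
\end{proof}

\head{Proof of Theorem \ref{main}.}
For $\phi(n)=n^2$ we have $\phi[n,m]=n+m$ and $\phi[n,m,l]=1$, so Theorem
\ref{curved} applies.

Consider the circle $n^2+r^2=D$, where $D$ is a positive integer. If $3$
divides $D$, then it divides both coordinates of every lattice point on
the circle. Dividing all frequencies by $3$ does not change the
distribution of $f$. So we may assume that $3\nmid D$.

The lattice points then fall into at most four classes modulo $3\Z^2$, and
it suffices to treat one class $(n_0,r_0)+3\Z^2$. Interchanging the
coordinates if necessary, assume that $3\nmid r_0$. The points in this
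class form the graph of a function $\phi$ with $\phi(n)^2=D-n^2$. Taking
the first and second divided differences of this identity gives
$$
 \phi[n,m]=-\frac{n+m}{\phi(n)+\phi(m)},\qquad
 \phi[n,m,l]=-\frac{1+\phi[n,m]\,\phi[m,l]}{\phi(n)+\phi(l)} .
$$
Modulo $3$, the first expression equals $-n_0/r_0$ and the second equals
$-D/(2r_0^3)\not\equiv0$. Thus $\phi$ is curved, and Theorem \ref{curved}
applies again.
\qed

\head{Proof of Corollary \ref{lambda p}.}
Let $\|f\|_2=1$ and let $f$ have at most $N$ nonzero coefficients. Then
$|f|\le\sqrt N$, so for $2\le p\le6$,
$$
 \|f\|_p^p\le 1+C\int_1^{\sqrt N}\lambda^{p-7}\,d\lambda .
$$
For $p=6$ this is at most $C\log N$. For $p<6$ it is at most $C/(6-p)$,
and $(6-p)^{-1/p}\le C(6-p)^{-1/6}$.
\qed

\section{The weak $L_6$ estimate}\label{s:weak}

Here we prove Theorem \ref{curved}. For $Y\subset X$ write
$$
 f_Y(x,y)=\sum_{n\in Y}a_ne(nx+\phi(n)y),\qquad
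 w(Y)=\sum_{n\in Y}|a_n|^2,
$$
and call $w(Y)$ the {\em mass} of $Y$. A {\em ball} is a residue class in
$\Z$ modulo a power of $3$. The main step is an estimate for the
interaction of a ball with its complement.

\begin{proposition}\label{bilinear}
Assume that $w(X)\le1$. Let $R$ be a ball, $X_0=X\cap R$ and
$X_1=X\setminus R$. Then for all $\lambda>0$,
$$
 \mu\{|f_{X_0}|>\lambda\ \text{and}\ |f_{X_1}|>\lambda\}
 \le C_0\lambda^{-6}.
$$
\end{proposition}

\noindent We first show that this is enough.

\head{Proof of Theorem \ref{curved}.}
Fix $X$ and $\phi$. Let $K$ be the least constant with which \eqref{weak}
holds for all coefficients $(a_n)_{n\in X}$. It is finite, because
$|f|\le(\#X)^{1/2}\|f\|_2$. Let $w(X)=1$. We claim that
\begin{equation}\label{contraction}
 \lambda^6\mu\{|f|>\lambda\}\le 0.8K+20^6\max(1,C_0)
 \qquad\text{for all }\lambda>0.
\end{equation}
This gives $K\le5\cdot20^6\max(1,C_0)$, as required. The claim is trivial
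for $\lambda<20$, so let $\lambda\ge20$.

Suppose that some point $n$ has mass greater than $1/2$. Since
$|a_n|\le1$, the inequality $|f|>\lambda$ implies
$|f_{X\setminus\{n\}}|>0.95\lambda$. Hence the left side of
\eqref{contraction} is at most $0.95^{-6}K/8\le0.8K$.

Now suppose that all points have mass at most $1/2$. Start with the ball
$\Z$, and repeatedly pass to the heaviest of the three balls of the next
modulus contained in the current one. Each step divides the mass by at
most $3$, and eventually the ball contains at most one point of $X$. So we
meet a ball $R$ for which $t=w(X\cap R)\in[1/6,1/2]$. Define $X_0$ and
$X_1$ as in Proposition \ref{bilinear}. If $|f|>\lambda$, then either one
of $|f_{X_0}|$, $|f_{X_1}|$ exceeds $0.95\lambda$, or both exceed
$\lambda/20$. Therefore
$$
 \lambda^6\mu\{|f|>\lambda\}
 \le0.95^{-6}\big(t^3+(1-t)^3\big)K+20^6C_0 .
$$
Here $t^3+(1-t)^3\le7/12$ and $0.95^{-6}\cdot7/12<0.8$. This proves
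\eqref{contraction}.
\qed

\head{A filtration adapted to a ball.}
We turn to Proposition \ref{bilinear}. Let $3^k$ be the modulus of $R$.
We may assume that $\lambda\ge21$. We may also assume that $X_0$ contains
two distinct points $n_0,m_0$, since otherwise $|f_{X_0}|\le1$.

Choose an integer $s\equiv\phi[n_0,m_0]\pmod{3^k}$ and replace $\phi(n)$ by
$\phi(n)-sn$. The new function is curved, and all the $f_Y$ undergo the
same measure preserving substitution $(x,y)\mapsto(x-sy,y)$. Thus we may
assume that $v(\phi[n_0,m_0])\ge k$.

Apply \eqref{slope identity} with $(n',m')=(n_0,m_0)$. For distinct $n,m$
with $n\equiv m\pmod{3^k}$ it gives
$\phi[n,m]\equiv(n-n_0)(u_1+u_2)\pmod{3^k}$, where $v(u_1+u_2)=0$. So for
such pairs
\begin{align}
 v(\phi[n,m])&\ge k &&\text{if }n,m\in X_0,\label{inner}\\
 v(\phi[n,m])&=v(n-n_0)<k &&\text{if }n,m\in X_1.\label{outer}
\end{align}

For $j\ge k$, consider the lattice and the finite subgroup of $\T^2$
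$$
 L_j=3^j\Z\times3^{j+k}\Z,\qquad
 G_j=(3^{-j}\Z/\Z)\times(3^{-j-k}\Z/\Z).
$$
Let $\E_jg$ be the average of the translates of $g$ by the elements of
$G_j$. The operator $\E_j$ keeps the frequencies in $L_j$ and removes all
others. Note that $G_j$ has index $9$ in $G_{j+1}$.

Call $n,m\in X$ equivalent if $\gamma(n)-\gamma(m)\in L_j$, and call the
equivalence classes {\em $j$-classes}. Each of them lies in $X_0$ or in
$X_1$. Expanding the square, we see that for every $Y\subset X$
\begin{equation}\label{average}
 \E_j|f_Y|^2=\sum_Q|f_{Y\cap Q}|^2,
\end{equation}
where the sum is over the $j$-classes $Q$.

\begin{lemma}\label{filtration}
Let $j\ge k$.

(i) Every $j$-class is the intersection of $X$ with a ball. The set $X_0$
is a $k$-class.

(ii) If $Y_0\subset X_0$ and $Y_1\subset X_1$, then
$$
 \E_j\big(|f_{Y_0}|^2|f_{Y_1}|^2\big)
 =\E_j|f_{Y_0}|^2\cdot\E_j|f_{Y_1}|^2 .
$$
\end{lemma}

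\begin{proof}
For distinct $n,m$ we have $v(\phi(n)-\phi(m))=v(n-m)+v(\phi[n,m])$.

(i) By \eqref{inner}, the $j$-class of a point $n\in X_0$ is
$X\cap(n+3^j\Z)$. By \eqref{outer}, the $j$-class of a point $n\in X_1$ is
$X\cap(n+3^{j+k-v(n-n_0)}\Z)$.

(ii) Let $n,m\in X_0$ and $n',m'\in X_1$, and suppose that
\begin{equation}\label{relation}
 \big(\gamma(n)-\gamma(m)\big)+\big(\gamma(n')-\gamma(m')\big)\in L_j .
\end{equation}
It suffices to show that both summands lie in $L_j$.

Put $i=v(n-m)$, so that $i\ge k$. Suppose that $i<j$. The first coordinate
of \eqref{relation} gives $v(n'-m')=i$. Then \eqref{outer} and
\eqref{inner} yield
$$
 v(\phi(n')-\phi(m'))<i+k\le v(\phi(n)-\phi(m)).
$$
Hence the second coordinate of \eqref{relation} has valuation less than
$i+k<j+k$, a contradiction. Thus $i\ge j$. By \eqref{inner} the first
summand lies in $L_j$, and then so does the second.
\end{proof}

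\head{Proof of Proposition \ref{bilinear}.}
Let $A$ denote the set whose measure is to be estimated, and put
$\delta=432/\lambda^2\le1$.

\smallskip
{\em Step 1: blocks of small mass.}
Order the integers lexicographically by their $3$-adic digits, beginning
with the units digit. In this order every ball is an interval. By Lemma
\ref{filtration}(i), every $j$-class is an interval of $X$.

Cut $X$ into consecutive intervals, called {\em blocks}, as follows. The
next block is the longest initial segment of the remaining points whose
mass is at most $\delta$; if this segment is empty, the next block is the
first remaining point. Every block is a single point or has mass at most
$\delta$, and two consecutive blocks have total mass greater than
$\delta$. So the number $M$ of blocks satisfies
\begin{equation}\label{M}
 M\le2/\delta+1\le3/\delta=\lambda^2/144 .
\end{equation}
Let $S=\sum_B|f_B|^2$, where the sum is over the blocks. By Lemma
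\ref{slopes}(ii),
\begin{equation}\label{variance}
 \|S-w(X)\|_2^2
 =\sum_B\ \sum_{\substack{n,m\in B\\ n\ne m}}|a_n|^2|a_m|^2\le\delta .
\end{equation}

{\em Step 2: the stopping time.}
For $j\ge k$ let $S_j=\E_jS$. By \eqref{average},
\begin{equation}\label{Sj}
 S_j=\sum_{B,Q}|f_{B\cap Q}|^2,
\end{equation}
where $B$ runs over the blocks and $Q$ over the $j$-classes. For large $j$
all $j$-classes are single points, so $S_j=w(X)\le1$. Define
$$
 U_j=\{S_j>2,\ \text{and}\ S_l\le2\ \text{for all}\ l>j\},\qquad j\ge k.
$$
These sets are disjoint, and $U_j$ is invariant under $G_j$. The function
$S_{j+1}$ is the average of nine translates of $S_j\ge0$, one of which is
$S_j$ itself. Hence
\begin{equation}\label{overshoot}
 S_j\le18\quad\text{on }U_j .
\end{equation}
By Jensen's inequality and the invariance of $U_j$,
$$
 \mu(U_j)\le\int_{U_j}(S_j-w(X))^2\le\int_{U_j}(S-w(X))^2 .
$$
Summing over $j$ and using \eqref{variance}, we get
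\begin{equation}\label{U small}
 \sum_{j\ge k}\mu(U_j)\le\delta .
\end{equation}

The sets $U_j$ cover $A$. Indeed, $X_0$ is a $k$-class, so \eqref{Sj} gives
$$
 |f_{X_0}|^2\le M\sum_B|f_{B\cap X_0}|^2\le MS_k .
$$
By \eqref{M}, it follows that $S_k>144$ on $A$.

\smallskip
{\em Step 3: the estimate on $U_j$.}
Fix $j\ge k$. Call a $j$-class {\em split} if it meets more than one block.
For $i=0,1$, let $Z_i$ be the union of the split $j$-classes contained in
$X_i$, and let $Y_i=X_i\setminus Z_i$.

Classes and blocks are intervals. So a split class that meets a block
contains the first or the last point of that block, and each block meets
at most two split classes. Thus $f_{Z_i}$ is a sum of at most $2M$ of the
functions $f_{B\cap Q}$. By the Cauchy-Schwarz inequality, \eqref{Sj},
\eqref{overshoot} and \eqref{M},
$$
 |f_{Z_i}|^2\le2MS_j\le\lambda^2/4\quad\text{on }U_j .
$$
Consequently $|f_{Y_0}|>\lambda/2$ and $|f_{Y_1}|>\lambda/2$ on $A\cap U_j$.

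Every class contained in $Y_i$ lies in a single block. Comparing
\eqref{average} with \eqref{Sj}, we find that $\E_j|f_{Y_i}|^2\le S_j$. Now
use the invariance of $U_j$, Lemma \ref{filtration}(ii) and
\eqref{overshoot}:
\begin{align*}
 (\lambda/2)^4\mu(A\cap U_j)
 &\le\int_{U_j}|f_{Y_0}|^2|f_{Y_1}|^2\\
 &=\int_{U_j}\E_j|f_{Y_0}|^2\cdot\E_j|f_{Y_1}|^2
 \le18^2\mu(U_j).
\end{align*}
Summing over $j$ and applying \eqref{U small}, we conclude that
$$
 \mu(A)\le16\cdot18^2\,\lambda^{-4}\delta=16\cdot18^2\cdot432\,\lambda^{-6}.
$$
The proposition is proved.
\qed

\section{Fourth moments of sifted sets}\label{s:sieve}

Theorem \ref{polynomials} uses only the distribution of the frequencies
modulo primes. In this section $p$ always denotes a prime.

\begin{definition}
Let $0<\kappa<1$. A prime $p$ is {\em $\kappa$-good} for a set
$\Gamma\subset\Z$ if the residues of $\Gamma$ lie in a set
$\Omega\subset\F_p$ such that $\#\Omega\le(1-\kappa)p$ and
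$$
 \Big|\sum_{r\in\Omega}e(jr/p)\Big|\le\kappa^{-1}\sqrt p
 \qquad\text{for }j=1,\dots,p-1 .
$$
\end{definition}

\begin{theorem}\label{sifted}
Let $N\ge3$ and $\Gamma\subset\Z\cap[-N,N]$. Assume that for every
$P\ge1/\kappa$, the sum of $\log p$ over the $\kappa$-good primes
$p\in(P/4,P]$ is at least $\kappa P$. Then every trigonometric polynomial
$f$ on $\T$ with frequencies in $\Gamma$ satisfies
$$
 \|f\|_4\le C(\kappa)\sqrt{\log N}\,\|f\|_2 .
$$
\end{theorem}

For the squares, take $\Omega$ to be the set of squares in $\F_p$. By the
evaluation of the quadratic Gauss sum, every odd prime is $\frac13$-good.
So the hypothesis holds with a small absolute constant $\kappa$. General
polynomials are treated at the end of the section.

\head{The proof.}
For a function $g$ on $\T$ put
$$
 A_pg(x)=\frac1p\sum_{j=0}^{p-1}g(x+j/p).
$$
This operator keeps exactly the frequencies divisible by $p$. Since a
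nonzero integer has few prime divisors, most of the functions $A_pg$ are
nearly constant.

\begin{lemma}\label{larger sieve}
Let $g$ be a Lipschitz function on $\T$ with $\|g'\|_2\le2\pi N$. Then
$$
 \sum_p\log p\ \Big\|A_pg-\int g\,\Big\|_2^2\le4\|g\|_2^2\log N+N^{-6}.
$$
\end{lemma}

\begin{proof}
By Parseval's identity, the left side equals
$\sum_{n\ne0}|\hat g(n)|^2\sum_{p\mid n}\log p$. The inner sum is at most
$\log|n|\le4\log N+n^2N^{-8}$, and $\sum n^2|\hat g(n)|^2\le N^2$.
\end{proof}

In the other direction, a large value of $f$ forces $A_p|f|$ to be large.

\begin{lemma}\label{pointwise}
If $f$ has frequencies in $\Gamma$ and $p$ is $\kappa$-good for $\Gamma$,
then $|f|\le\kappa^{-2}\sqrt p\ A_p|f|$ everywhere.
\end{lemma}

\begin{proof}
Let $h(j)=\frac1p\sum_{r\in\Omega}e(-jr/p)$. For each $n\in\Gamma$ we have
$\sum_jh(j)e(jn/p)=1$, so
$$
 f(x)=\sum_{j=0}^{p-1}h(j)f(x+j/p).
$$
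Here $0\le h(0)\le1-\kappa$, and $|h(j)|\le\kappa^{-1}p^{-1/2}$ for
$j\ne0$. Move the term $j=0$ to the left side and take absolute values.
\end{proof}

\head{Proof of Theorem \ref{sifted}.}
Let $\|f\|_2=1$. Then $|f|\le\sqrt{2N+1}$, $\int|f|\le1$ and
$\|f'\|_2\le2\pi N$. Consider the sets $V_p=\{A_p|f|\ge2\}$; the set $V_p$
is invariant under translation by $1/p$. Chebyshev's inequality and Lemma
\ref{larger sieve} for $g=|f|$ give
\begin{equation}\label{budget}
 \sum_p\mu(V_p)\log p\le5\log N .
\end{equation}

Let $\lambda\le\sqrt{2N+1}$ be a power of $2$ for which
$P=\kappa^4\lambda^2/4\ge1/\kappa$. Let $\mathcal P_\lambda$ be the set of
$\kappa$-good primes in $(P/4,P]$, and put
$$
 \vartheta=\sum_{p\in\mathcal P_\lambda}\log p,\qquad
 \sigma_\lambda=\sum_{p\in\mathcal P_\lambda}\mu(V_p)\log p .
$$
By the hypothesis and Chebyshev's bound for primes,
$\kappa P\le\vartheta\le2P$. The sets $\mathcal P_\lambda$ are disjoint for
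different $\lambda$, so $\sum_\lambda\sigma_\lambda\le5\log N$ by
\eqref{budget}.

Define $g=\min\big(1,(|f|/\lambda-1)_+\big)$ and $\nu=\int g$. Then
$\|g'\|_2\le2\pi N$, $\|g\|_2^2\le\nu$ and
$$
 \mu\{|f|\ge2\lambda\}\le\nu\le\lambda^{-2}.
$$
In particular $\vartheta\nu\le1$. For $p\in\mathcal P_\lambda$, Lemma
\ref{pointwise} shows that $g$ vanishes outside $V_p$. Hence
$$
 \nu=\int_{V_p}g=\int_{V_p}A_pg\le\mu(V_p)^{1/2}\|A_pg\|_2 .
$$
Multiply by $\log p$, sum over $\mathcal P_\lambda$, and apply the
Cauchy-Schwarz inequality followed by Lemma \ref{larger sieve}:
$$
 (\vartheta\nu)^2
 \le\sigma_\lambda\sum_{p\in\mathcal P_\lambda}\|A_pg\|_2^2\log p
 \le\sigma_\lambda\big(\vartheta\nu^2+4\nu\log N+N^{-6}\big).
$$
If $\nu\ge N^{-6}$, the last bracket is at most $6\nu\log N$, and so
$\vartheta^2\nu\le6\sigma_\lambda\log N$. In all cases, therefore,
$$
 \lambda^4\mu\{|f|\ge2\lambda\}
 \le C(\kappa)\,\sigma_\lambda\log N+\lambda^4N^{-6}.
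$$
Sum over $\lambda$. The small values of $|f|$ excluded by the condition
$P\ge1/\kappa$ contribute at most $C(\kappa)$ to $\int|f|^4$. We obtain
$\|f\|_4^4\le C(\kappa)\log^2N$.
\qed

\head{Polynomial sequences.}
To find good primes for a general polynomial we use the following
consequence of \cite[Theorem 6]{Bom}.

\begin{bombieri}
Let $Y$ be an affine curve over $\F_p$, possibly reducible, of degree at
most $D$ in an affine space of dimension at most $D$. Let $h$ be a
polynomial over $\F_p$ of degree at most $D$ which is nonconstant on every
geometrically irreducible component of $Y$. If $p$ is sufficiently large
in terms of $D$, then
$$
 \Big|\sum_{z\in Y(\F_p)}e(h(z)/p)\Big|\le C(D)\sqrt p .
$$
\end{bombieri}

\head{Proof of Theorem \ref{polynomials}.}
Let $d=\deg q$, and let $p\equiv1\pmod d$ be a large prime not dividing
the leading coefficient of $q$. For $r\in\F_p$ let $\rho(r)\le d$ be the
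number of solutions of $q(n)=r$ in $\F_p$. We check that $p$ is good for
$q(\Z)$ with $\Omega=\{r:\rho(r)\ge1\}$.

The size of $\Omega$ is bounded by the classical power sum argument,
cf.\ \cite{W}. Let $t=(p-1)/d$. The sum of the values of a polynomial over
$\F_p$ is zero if its degree is less than $p-1$, and nonzero if its degree
equals $p-1$. Hence, in $\F_p$,
$$
 \sum_r(\rho(r)-1)r^i=\sum_nq(n)^i-\sum_rr^i
$$
vanishes for $0\le i<t$ and does not vanish for $i=t$. By the
nonvanishing of Vandermonde determinants, $\rho(r)\ne1$ for more than $t$
values of $r$. The integers $\rho(r)-1$ sum to zero, so $\rho(r)=0$ for at
least half of these values. Thus $\#\Omega\le p-(p-1)/(2d)$.

Next, the indicator of $\Omega$ equals $1-\prod_{l=1}^d(1-\rho/l)$. This is
a linear combination of $\rho,\dots,\rho^d$ whose coefficients depend only
on $d$. For $1\le i\le d$ and $p\nmid j$ we have
$$
 \sum_r\rho(r)^ie(jr/p)=\sum_{z\in Y_i(\F_p)}e(jq(z_1)/p),
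 \qquad Y_i=\{q(z_1)=\dots=q(z_i)\}.
$$
The set $Y_i$ is cut out by $i-1$ equations in $i$ variables, and the
function $q(z_1)$ has finite fibers on it. So $Y_i$ is a curve of degree at
most $d^{i-1}$, and $q(z_1)$ is nonconstant on each of its components. By
Bombieri's estimate, the sums above are at most $C(d)\sqrt p$ in absolute
value.

Thus all large primes $p\equiv1\pmod d$ are $\kappa$-good for $q(\Z)$ when
$\kappa$ is small enough. By the prime number theorem in arithmetic
progressions, the hypothesis of Theorem \ref{sifted} holds with some
$\kappa=\kappa(q)$. Finally, $|q(n)|\le C(q)N^d$ for $1\le n\le N$, and $q$
takes each value at most $d$ times, so that
$$
 \Big\|\sum_{n=1}^Na_ne(q(n)x)\Big\|_2^2\le d\sum_{n=1}^N|a_n|^2 .
$$
An application of Theorem \ref{sifted} completes the proof.
\qed

\end{document}
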